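\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Cn}{\mathrm{C}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Prob}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\La}{\mathcal{L}}

\begin{document}

\title[A local lemma for random matrices]{A local lemma for random matrices \\ and the probability of a random paving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local lemma for sums of independent random matrices. If there are $n$ summands, each of rank at most $r$, then for every $\ell\ge\log(2r)$ the matrix Bernstein bound holds with $\ell$ in place of the logarithm of the dimension, on an event of probability at least $\exp(-n\e^{-\ell})$. One consequence is a Kadison--Singer theorem for matrices of rank $r$ with the optimal factor $\sqrt{\log r}$. Another is a lower bound on the probability that a random partition of constant size paves a matrix. This bound has the theorem of Marcus, Spielman, and Srivastava at one end of its range and the random paving theorem of Bourgain and Tzafriri at the other. The main argument is an elementary analysis of a local minimum of a resolvent barrier.
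\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ matrix with $\norm{A}\le1$, where $\norm{\cdot}$ is the spectral norm. A coloring $\chi$ of $[n]=\{1,\dots,n\}$ with $m$ colors determines the block-diagonal matrix
$$
A_\chi=\sum\nolimits_{c=1}^m P_{\chi^{-1}(c)}\,A\,P_{\chi^{-1}(c)},
$$
where $P_J$ projects onto the coordinates in $J$. We call $\chi$ an \emph{$\eps$-paving} of $A$ if $\norm{A_\chi}\le\eps$. A \emph{random coloring} assigns independent, uniformly distributed colors. A matrix is \emph{hollow} if its diagonal vanishes.

Two theorems produce pavings with a number of colors that does not depend on $n$. Bourgain and Tzafriri \cite{BT91} showed that a random coloring succeeds when the entries of $A$ are at most $(\log n)^{-1-\gamma}$, and Tropp \cite{Tro08} derived their result from the noncommutative Khintchine inequality. Marcus, Spielman, and Srivastava \cite{MSS15} solved the Kadison--Singer problem by paving every hollow matrix. In their setting, the successful colorings can be exponentially rare.

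The same division runs through the theory of independent sums of matrices. Concentration inequalities \cite{Tro12} describe the typical outcome, and they pay for the logarithm of the dimension. Interlacing polynomials find one good outcome, and they pay for a power of the rank of the summands. For scalar variables, the Lov\'asz local lemma \cite{EL75} connects the two regimes: it replaces the number of bad events by the number that interact locally, and it bounds the probability of avoiding them all.

\begin{problem}
Does the matrix Bernstein inequality hold with positive probability when the dimension is replaced by the rank of a summand? If so, how large is the probability?
\end{problem}

Earlier work concentrates on choosing signs $s_i$ to make $\norm{\sum_i s_iA_i}$ small, for fixed Hermitian matrices $A_i$. Write $\sigma^2=\norm{\sum_iA_i^2}$. The closest results known to us are the following.\footnote{The preprints \cite{Kat26b,AS26} are described from memory. No proof below depends on them.}

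\begin{enumerate}\setlength{\itemsep}{0.3pc}
\item For rank one, Kyng, Luh, and Song \cite{KLS20} achieve $4\sigma$. Polynomial-time algorithms for the rank-one problem were found recently \cite{EJ26,Kat26a,JSS26}.
\item Suppose that the $A_i$ are positive semidefinite, sum to the identity, and have norm at most $\delta$ and rank at most $r$. Cohen \cite{Coh16} and Br\"and\'en \cite{Bra18} achieve $\mathrm{O}(\sqrt{\delta r})$, and Kathuria \cite{Kat26b} achieves $\mathrm{O}(\sqrt\delta\log(2r))$.
\item When the Frobenius norms of the $A_i$ are $\mathrm{O}(\sigma)$, Akbas and Sra \cite{AS26} achieve $\mathrm{O}(\sigma)$, together with a small-ball estimate for random signs.
\end{enumerate}

We answer the problem for arbitrary distributions. Throughout, $\Cn$ denotes a universal constant whose value may change.

\begin{thm}[Matrix Local Lemma]\label{thm:lll}
Let $X_1,\dots,X_n$ be independent random Hermitian matrices of the same dimension. Suppose that $\rank X_i\le r$ and $\norm{X_i}\le L$ almost surely, and set $\sigma^2=\norm{\sum_i\E X_i^2}$. For every $\ell\ge\log(2r)$,
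$$
\Prob{\norm{\sum\nolimits_i(X_i-\E X_i)}\le \Cn\bigl(\sigma\sqrt{\ell}+L\ell\bigr)}\ \ge\ \exp\bigl(-n\e^{-\ell}\bigr).
$$
\end{thm}

At $\ell=\log(2nr)$, this is a Bernstein bound that holds with constant probability. At $\ell=\log(2r)$, it is an existence theorem in which neither the dimension nor the number of summands appears. The next statement is the corresponding form of Weaver's problem \cite{Wea04}.

\begin{cor}[Partitions in Higher Rank]\label{cor:weaver}
Let $A_1,\dots,A_n$ be positive semidefinite with $\sum_iA_i\preceq I$, $\norm{A_i}\le\delta$, and $\rank A_i\le r$. Let $\chi$ be a random coloring of $[n]$ with $m$ colors, and let $\ell\ge\log(2r)$. With probability at least $\exp(-n\e^{-\ell})$, every color $c$ satisfies
$$
\norm{\sum\nolimits_{\chi(i)=c}A_i-\frac1m\sum\nolimits_iA_i}\le\Cn\Bigl(\sqrt{\delta\ell/m}+\delta\ell\Bigr).
$$
\end{cor}

\begin{proof}
Let $X_i$ be the block-diagonal matrix with $A_i$ in block $\chi(i)$ and zero in the other $m-1$ blocks. Apply Theorem \ref{thm:lll} with $L=\delta$ and $\sigma^2\le\delta/m$.
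\end{proof}

Our second theorem places the two paving results on a single scale.

\begin{thm}[Probability of a Random Paving]\label{thm:paving}
For $\gamma>0$ and $\eps\in(0,1)$, there is an integer $m=m(\gamma,\eps)$ with the following property. Let $\ell\ge1$, and let $A$ be a hollow $n\times n$ matrix with $\norm{A}\le1$ and
$$
|a_{jk}|\le\ell^{-1-\gamma}\qquad\text{for all $j,k$.}
$$
Then a random coloring with $m$ colors is an $\eps$-paving of $A$ with probability at least $\exp(-n\e^{-\ell})$.
\end{thm}

When $\ell=1$, the condition on the entries is automatic, and we have the paving theorem of \cite{MSS15}. When $\ell=\log n$, the probability is at least $1/\e$, and we have the theorem of Bourgain and Tzafriri. The same number of colors serves for every $\ell$. The proof draws on both endpoints, and Theorem \ref{thm:lll} supplies the link.

The proof of Theorem \ref{thm:lll} follows a plan that appears in \cite{EJ26,Kat26a,JSS26}. A fractional signing is protected by a resolvent barrier, in the tradition of \cite{BSS12}, and by a reserve that is concave in each coordinate. One then shows that a fractional point can always be improved. A power of the local resolvent data is also used in \cite{Kat26b} to handle higher rank. In our argument, each summand imposes just one scalar constraint, a Schatten norm of the resolvent on its range. We also allow a summand to give up individual eigenvectors. These two devices reduce the search for an improving direction to a count of dimensions. Other borrowed ideas are credited where they occur.

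\section{Problem Simplifications}

We first reduce Theorem \ref{thm:lll} to a deterministic statement. Call $\kappa$ a \emph{signing constant} if, for every $r$, each finite family of Hermitian matrices $A_i$ of rank at most $r$ admits signs $s_i\in\{\pm1\}$ with
\begin{equation}\label{eqn:signing}
\norm{\sum\nolimits_is_iA_i}\le\kappa\sqrt{\log(2r)}\,\norm{\sum\nolimits_iA_i^2}^{1/2}.
\end{equation}

Because the rank enters only through its logarithm, we can afford to sign many copies of a family at once. This turns existence into a probability bound. The idea of passing to replicas for this purpose appears in \cite{AS26}.

\begin{prop}[Replica Principle]\label{prop:replica}
Let $\kappa$ be a signing constant, let $A_1,\dots,A_n$ be Hermitian of rank at most $r$, and let $\eps_1,\dots,\eps_n$ be independent uniform signs. For every positive integer $K$,
$$
\Prob{\norm{\sum\nolimits_i\eps_iA_i}\le\kappa\sqrt{\log(2rK)}\,\norm{\sum\nolimits_iA_i^2}^{1/2}}\ge2^{-n/K}.
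$$
\end{prop}

\begin{proof}
Let $G\subset\{\pm1\}^n$ be the event in question. Fix any $n\times K$ array of signs $(\eps_{ia})$. The matrices $\bigoplus_{a=1}^K\eps_{ia}A_i$ have rank at most $rK$, and the sum of their squares has norm $\norm{\sum_iA_i^2}$. By \eqref{eqn:signing}, we can change the signs of some rows of the array so that all $K$ columns belong to $G$. Each array in $G^K$ arises in this way from at most $2^n$ arrays. Hence $2^{nK}\le2^n|G|^K$.
\end{proof}

Next, we pass from signs to general distributions by repeated halving, a classical device in discrepancy theory \cite{LSV86}.

\begin{prop}[Halving]\label{prop:halving}
If a signing constant $\kappa$ exists, then Theorem \ref{thm:lll} holds with a constant that depends only on $\kappa$.
\end{prop}

\begin{proof}
We may assume $L>0$. Suppose first that each $X_i$ is uniform on a list of $2^J$ matrices, with repetitions allowed. We sample in stages $j=J,J-1,\dots,1$. At the start of stage $j$, every list has length $2^j$. Split each list into pairs $(U,U')$, and keep one member of each pair according to a fresh random sign. The final survivors have the joint law of $X_1,\dots,X_n$.

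Summing over all entries of the lists of length $2^j$, define
$$
\Sigma_j=2^{-j}\sum U,\qquad V_j=2^{-j}\sum U^2,\qquad v_j=\norm{V_j}^{1/2}.
$$
Then $\Sigma_J=\sum_i\E X_i$ and $v_J=\sigma$, while $\Sigma_0$ has the law of $\sum_iX_i$. Moreover,
$$
(\Sigma_{j-1}-\Sigma_j)\oplus L^{-1}(V_{j-1}-V_j)
=\sum_{\text{pairs}}\pm\,2^{-j}\bigl[(U-U')\oplus L^{-1}(U^2-U'^2)\bigr].
$$
This random signed sum has $n2^{j-1}$ terms of rank at most $4r$. The inequalities $(U-U')^2\preceq2U^2+2U'^2$ and $U^4\preceq L^2U^2$ show that the sum of their squares has norm at most $2^{1-j}v_j^2$.

Apply Proposition \ref{prop:replica}, conditional on the earlier stages, with $K=\lceil4^j\e^\ell\rceil$. Since $\ell\ge\log(2r)$, we have $\log(8rK)\le7j\ell$. Put $a_j=\kappa(14j2^{-j})^{1/2}$. With conditional probability at least $\exp(-2^{-j}n\e^{-\ell})$,
$$
\norm{\Sigma_{j-1}-\Sigma_j}\le a_j\sqrt\ell\,v_j
\qquad\text{and}\qquad
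v_{j-1}^2\le v_j^2+La_j\sqrt\ell\,v_j.
$$
All stages succeed with probability at least $\exp(-n\e^{-\ell})$. In that case $v_{j-1}\le v_j+La_j\sqrt\ell$ for each $j$. Writing $a=\sum_{j\ge1}a_j<\infty$, we obtain $v_j\le\sigma+aL\sqrt\ell$, and so
$$
\norm{\Sigma_0-\Sigma_J}\le a\sigma\sqrt\ell+a^2L\ell.
$$

In general, $X_i$ takes values in the compact set of Hermitian matrices with rank at most $r$ and norm at most $L$. Its law is a weak limit of uniform laws on lists of length $2^J$ from this set, and the first two moments converge. The portmanteau theorem for closed sets gives the probability bound with any strictly larger threshold. Let the threshold decrease to its stated value.
\end{proof}

\section{The Main Result}

It remains to find a signing constant. We prove a more flexible statement, in which a factorization takes the place of the rank. The symbol $\norm{\cdot}_p$ denotes the Schatten $p$-norm.

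\begin{thm}\label{thm:main}
Let $p$ be a positive integer. For $i=1,\dots,n$, suppose that $A_i=B_iC_i$, where $B_i$ and $C_i$ are commuting Hermitian matrices and $\Tr C_i^{2p}\le1$. Then there are signs $s_i$ such that
$$
\lambda_{\max}\Bigl(\sum\nolimits_is_iA_i\Bigr)\le60\sqrt p\,\norm{\sum\nolimits_iB_i^2}^{1/2}.
$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:lll} from Theorem \ref{thm:main}]
Given Hermitian matrices $A_i$ of rank at most $r$, put $\tilde A_i=A_i\oplus(-A_i)$, so that $\lambda_{\max}(\sum_is_i\tilde A_i)=\norm{\sum_is_iA_i}$. Take $p=\lceil\log(2r)\rceil$. Let $C_i$ be $(2r)^{-1/2p}$ times the projector onto the range of $\tilde A_i$, and let $B_i=(2r)^{1/2p}\tilde A_i$. Since $(2r)^{1/2p}\le\sqrt\e$ and $p\le2\log(2r)$, Theorem \ref{thm:main} shows that $140$ is a signing constant. Now invoke Proposition \ref{prop:halving}.
\end{proof}

The choice $C_i=|\tilde A_i|^{1/2}/\Vert\tilde A_i\Vert_p^{1/2}$ gives a bound with no assumption on the rank. For every positive integer $p$, there are signs with
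$$
\norm{\sum\nolimits_is_iA_i}\le60\sqrt{2p}\,\norm{\sum\nolimits_i\norm{A_i}_p|A_i|}^{1/2}.
$$

Three examples show how much of this can be improved.

\emph{The rank.} Let $A_1,\dots,A_k$ be diagonal matrices whose rows list all $r=2^k$ sign patterns. Every signed sum has norm $k=\sigma\sqrt{\log_2r}$, so the order of \eqref{eqn:signing} is optimal. Similarly, for $k^2\le r\le2^k$, there are systems of $r$ subsets of $[k]$ with discrepancy of order $\sqrt{k\log r}$; see \cite[Ch.~4]{Mat99}. Let $A_i$ be the diagonal matrix that records the sets containing $i$, divided by $k$. We see that the error $\sqrt{\delta\log r}$ in Corollary \ref{cor:weaver}, with $m=2$, is optimal for $\delta^{-2}\le r\le2^{1/\delta}$.

\emph{The probability in Theorem \ref{thm:lll}.} Take a diagonal matrix with $n/k$ independent entries, each a sum of $k$ random signs. Here $r=L=1$ and $\sigma^2=k$. If $k$ is a large constant multiple of $\ell$, the threshold in the theorem is less than $k$. The event then has probability at most $(1-2^{-k})^{n/k}\le\exp(-n\e^{-\Cn\ell})$.

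\emph{The probability in Theorem \ref{thm:paving}.} Take a direct sum of hollow $k\times k$ matrices whose off-diagonal entries equal $1/k$, where $k\ge2$. If $\eps<1/2$, an $\eps$-paving leaves no summand monochromatic. Its probability is therefore at most $\exp(-n(2m)^{-k})$. In particular, Theorem \ref{thm:paving} fails for $-1<\gamma<0$.

We do not treat the endpoint $\gamma=0$, and we have not optimized $m(\gamma,\eps)$. Nor do we know whether the rank in \eqref{eqn:signing} can be replaced by $1+\max_i\norm{A_i}_2^2/\sigma^2$. Such a result would be needed to cover summands of very high rank and small Frobenius norm, as in \cite{AS26}.

\section{Proof of Theorem \ref{thm:main}}

We minimize a barrier over a set of partial signings, and we show that a minimizer is a complete signing. The argument needs one calculation, whose proof is postponed to Section \ref{sec:deriv}. For a nonzero Hermitian matrix $C$ and a positive definite matrix $\Delta$, define
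$$
g_C(\Delta)=\norm{C\Delta^{-1}C}_p.
$$
This function is smooth and positive, and it decreases as $\Delta$ increases in the semidefinite order.

\begin{prop}[Derivative Estimates]\label{prop:deriv}
Fix $C$ and $\Delta$, and put $Y=\Delta^{-1}$. There is a nonzero positive semidefinite matrix $S_C$ such that, for every Hermitian $H$, the function $g(t)=g_C(\Delta-tH)$ satisfies
\begin{align*}
g'(0)&=\Tr(S_CH),\\
g'(0)^2&\le g(0)\Tr(S_CHYH),\\
g''(0)&\le(p+1)\Tr(S_CHYH).
\end{align*}
For $p=1$ and $C=I$, we have $g_C(\Delta)=\Tr\Delta^{-1}$ and $S_C=Y^2$.
\end{prop}

Discard the indices with $A_i=0$. For the rest of this section, set
$$
\sigma^2=\norm{\sum\nolimits_iB_i^2},\qquad\Lambda=400p,\qquad\psi(x)=\Lambda(2-x^2).
$$
On $[-1,1]$, we have $\Lambda\le\psi\le2\Lambda$, $|\psi'|\le2\Lambda$, and $\psi''=-2\Lambda$.

\subsection{Step 1: A Minimization Problem}

For each $i$, fix an orthonormal basis of joint eigenvectors of $B_i$ and $C_i$. Let $E_i$ be the set of basis vectors on which $A_i$ does not vanish. A \emph{configuration} consists of a real number $u$ and, for each index $i$, data of one of two kinds.

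\begin{itemize}
\item A \emph{closed} index carries a sign $s_i$. It contributes $M_i=s_iA_i$.
\item An \emph{open} index carries numbers $x_i\in[-1,1]$ and $z_i\ge0$ and a nonempty subset of $E_i$, whose members are the \emph{retained} vectors. If $\Pi_i$ projects onto their span, the index contributes
$$
M_i=x_iA_i\Pi_i+z_iB_i^2\Pi_i+|A_i|(I-\Pi_i).
$$
\end{itemize}

The three terms are a fractional sign, a reserve, and a worst-case payment for the vectors that have been given up. A configuration is \emph{feasible} if
$$
\Delta=uI-\sum\nolimits_iM_i\succ0
\qquad\text{and}\qquad
z_i\ge\psi(x_i)\,g_{C_i\Pi_i}(\Delta)\quad\text{for each open $i$.}
$$
Its \emph{cost} is $u+\tau\Tr\Delta^{-1}$, where $\tau>0$ is a small parameter.

For a first configuration, let every index be open with all of $E_i$ retained, and take
$$
x_i=0,\qquad z_i=z=\sqrt{2\Lambda}/\sigma,\qquad u=2z\sigma^2.
$$
Then $\Delta\succeq z\sigma^2I$. Since $\Tr C_i^{2p}\le1$, we have $\psi(0)\,g_{C_i\Pi_i}(\Delta)\le2\Lambda/(z\sigma^2)=z$, so the configuration is feasible. Here $u=2\sigma\sqrt{800p}<57\sigma\sqrt p$. Fix $\tau$ so small that the cost is at most $60\sigma\sqrt p$.

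The minimum cost is attained. Indeed, there are finitely many choices for the discrete data. The condition $\Delta\succ0$ bounds $u$ from below, so a bound on the cost controls both $u$ and $\Tr\Delta^{-1}$. It also controls each $z_i$, because $B_i^2\Pi_i\ne0$. Thus the feasible configurations of bounded cost form a compact set.

Among the minimizers, choose one with the smallest total number of retained vectors. If all its indices are closed, then
$$
\lambda_{\max}\Bigl(\sum\nolimits_is_iA_i\Bigr)<u\le60\sigma\sqrt p,
$$
and we are done. Suppose instead that it has $N\ge1$ open indices. We will reach a contradiction.

\subsection{Step 2: Pruning}

A change that decreases some $M_i$ in the semidefinite order increases $\Delta$. It therefore preserves the constraints of the other indices, and it does not increase the cost. We use this observation three times.

First, $|x_i|<1$ for each open $i$. Otherwise we could close $i$ with the sign $x_i$, since $x_iA_i\preceq M_i$, and fewer vectors would be retained.

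Second, consider a retained vector on which $B_i$ and $C_i$ have eigenvalues $\beta$ and $\omega$. We claim that
\begin{equation}\label{eqn:light}
z_i|\beta|<2|\omega|.
\end{equation}
If not, the corresponding eigenvalue of $M_i$ satisfies $x_i\beta\omega+z_i\beta^2\ge|\beta\omega|$. Giving up this vector then decreases $M_i$. It also preserves the constraint of index $i$, because a compression does not increase a Schatten norm. If no retained vector remains, we close $i$ with either sign, using $\pm A_i\preceq|A_i|$. In both cases we obtain a minimizer with fewer retained vectors, which is impossible.

Third, each constraint holds with equality. Otherwise we could lower $z_i$ slightly, which strictly lowers $\Tr\Delta^{-1}$.

From now on, the discrete data are fixed, and sums run over open indices. To lighten the notation, we write $A_i,B_i,C_i$ for $A_i\Pi_i,B_i\Pi_i,C_i\Pi_i$. At the minimizer, put
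$$
Y=\Delta^{-1},\qquad g_i=g_{C_i}(\Delta),\qquad S_i=S_{C_i},\qquad\psi_i=\psi(x_i).
$$
Thus $z_i=\psi_ig_i>0$. By \eqref{eqn:light}, $z_iB_i=D_iC_i$ for a Hermitian matrix $D_i$ that commutes with $C_i$ and has norm at most $2$. Consequently,
\begin{equation}\label{eqn:local}
\norm{C_iYC_i}\le g_i\qquad\text{and}\qquad z_i^2\norm{B_iYB_i}\le4g_i.
\end{equation}

\subsection{Step 3: Lagrange Multipliers}

Raising one reserve forces the others to rise. This feedback is recorded by the nonnegative $N\times N$ matrix
$$
T_{ij}=\frac{\partial(\psi_ig_i)}{\partial z_j}=\psi_i\Tr(S_iB_j^2).
$$
We claim that its spectral radius $\vartheta$ is less than one.

Suppose that $\vartheta\ge1$, and let $v\ne0$ be a nonnegative eigenvector with $Tv=\vartheta v$. Replace $z$ by $z-tv$ and $u$ by $u+Kt^2$, for small $t>0$. Then $\psi_ig_i$ becomes
$$
z_i-t\vartheta v_i-Kt^2\psi_i\Tr S_i+\mathrm{O}(t^2)+\mathrm{O}_K(t^3),
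$$
where the first error term does not depend on $K$. Since $\Tr S_i>0$, a large fixed $K$ makes this at most $z_i-tv_i$ for all small $t$. The new configuration is feasible, and its cost has changed by
$$
-\tau t\sum\nolimits_jv_j\Tr(Y^2B_j^2)+\mathrm{O}_K(t^2)<0.
$$
This proves the claim.

Let $b_j=\Tr(Y^2B_j^2)>0$, and define $\lambda=(I-T^{\mathsf T})^{-1}b$. The Neumann series shows that each $\lambda_j$ is positive. The equation $\lambda=b+T^{\mathsf T}\lambda$ can be written as
\begin{equation}\label{eqn:mult}
\lambda_j=\Tr(SB_j^2),\qquad\text{where}\quad S=Y^2+\sum\nolimits_i\lambda_i\psi_iS_i.
\end{equation}

Hold $u$ and $\lambda$ fixed, and consider the Lagrangian
$$
\La(x,z)=\Tr\Delta^{-1}+\sum\nolimits_i\lambda_i\bigl[\psi(x_i)\,g_{C_i}(\Delta)-z_i\bigr],
$$
where $\Delta$ is now an affine function of $(x,z)$. By \eqref{eqn:mult}, $\partial_z\La=0$ at the minimizer. Since $I-T$ is invertible, the equations $z_i=\psi(x_i)g_{C_i}(\Delta)$ define a smooth function $z(x)$ nearby. The resulting configurations are feasible, so $\La(x,z(x))=\Tr\Delta^{-1}$ has a local minimum at our point. In its second derivative, the term containing $z''$ is multiplied by $\partial_z\La$ and vanishes. Therefore, \emph{the Hessian of $\La$ is positive semidefinite on the tangent space $\mathcal{T}$ of the graph of $z(x)$.} This space has dimension $N$.

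\subsection{Step 4: The Second Variation}

We describe a direction by $(h,k)\in\mathbb{R}^N\times\mathbb{R}^N$, moving $x_i$ to $x_i+th_i$ and $z_i$ to $z_i(1+tk_i)$. Then $\Delta$ moves to $\Delta-tH$, where
$$
H=\sum\nolimits_ih_iA_i+\sum\nolimits_ik_iz_iB_i^2.
$$
Introduce the quantities
$$
\En(H)=\Tr(SHYH),\qquad w_i=\lambda_ig_i,\qquad\varphi_i=\Tr(S_iH)/g_i.
$$
Here $\En$ is a positive semidefinite quadratic form, the weights $w_i$ are positive, and $\varphi_i$ is the logarithmic derivative of $g_i$.

Multiply the second estimate in Proposition \ref{prop:deriv} by $\lambda_i\psi_i/g_i$, and sum over $i$. Since $\psi_i\ge\Lambda$,
\begin{equation}\label{eqn:phi}
\Lambda\sum\nolimits_iw_i\varphi_i^2\le\En(H).
\end{equation}
The third estimate, applied to each $g_i$ and to $\Tr\Delta^{-1}$, bounds the second derivative of $\La$ in this direction:
$$
\La''\le(p+1)\En(H)+\sum\nolimits_iw_i\bigl[2\psi'(x_i)h_i\varphi_i-2\Lambda h_i^2\bigr].
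$$
We have $2|\psi'(x_i)h_i\varphi_i|\le\Lambda h_i^2+4\Lambda\varphi_i^2$. Together with \eqref{eqn:phi}, this gives
\begin{equation}\label{eqn:second}
\La''\le(p+5)\En(H)-\Lambda\sum\nolimits_iw_ih_i^2.
\end{equation}

If $(h,k)\in\mathcal{T}$, differentiating $z_i=\psi(x_i)g_i$ yields $k_i=(\psi'(x_i)/\psi_i)h_i+\varphi_i$. Hence $k_i^2\le8h_i^2+2\varphi_i^2$, and \eqref{eqn:phi} implies
\begin{equation}\label{eqn:tangent}
\sum\nolimits_iw_i(h_i^2+k_i^2)\le9\sum\nolimits_iw_ih_i^2+\frac2\Lambda\En(H)
\qquad\text{on $\mathcal{T}$.}
\end{equation}

\subsection{Step 5: Counting Dimensions}

We finish by averaging over $\mathcal{T}$, in the spirit of the covariance arguments in \cite{BDG19}. Give $\mathbb{R}^N\times\mathbb{R}^N$ the Euclidean norm whose square is $\sum_iw_i(h_i^2+k_i^2)$. By \eqref{eqn:local} and \eqref{eqn:mult},
\begin{align*}
\En(A_i)&=\Tr(B_iSB_i\cdot C_iYC_i)\le\lambda_ig_i=w_i,\\
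\En(z_iB_i^2)&=z_i^2\Tr(B_iSB_i\cdot B_iYB_i)\le4\lambda_ig_i=4w_i.
\end{align*}
Thus the form $(h,k)\mapsto\En(H)$ has trace at most $5N$ on the whole space. Being positive semidefinite, it has trace at most $5N$ on $\mathcal{T}$.

Let $Z$ be the trace on $\mathcal{T}$ of the form $\sum_iw_ih_i^2$. Sum \eqref{eqn:tangent} over an orthonormal basis of $\mathcal{T}$ to obtain $N\le9Z+10N/\Lambda$. Since $\Lambda\ge100$, it follows that $Z\ge N/10$. Now sum \eqref{eqn:second} over the same basis. The trace of the Hessian of $\La$ on $\mathcal{T}$ is at most
$$
5(p+5)N-\Lambda N/10=(25-35p)N<0.
$$
This contradicts Step 3, and Theorem \ref{thm:main} is proved. \qed

\section{Proof of the Derivative Estimates}\label{sec:deriv}

This section proves Proposition \ref{prop:deriv}. Put
$$
Q=Y^{1/2}C^2Y^{1/2},\qquad G=Y^{1/2}HY^{1/2},\qquad S_C=g(0)^{1-p}\,Y^{1/2}Q^pY^{1/2}.
$$
Since $(\Delta-tH)^{-1}=Y^{1/2}(I-tG)^{-1}Y^{1/2}$, cycling the trace gives
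$$
f(t):=g(t)^p=\Tr\bigl[Q(I-tG)^{-1}\bigr]^p.
$$
Expand $(I-tG)^{-1}=I+tG+t^2G^2+\cdots$. The coefficient of $t$ in $f$ is $p\Tr(Q^pG)$. The coefficient of $t^2$ consists of $p\Tr(Q^pG^2)$ and $\binom p2$ terms of the form $\Tr(Q^aGQ^{p-a}G)$. In an eigenbasis of $Q$, with eigenvalues $q_j\ge0$, the weighted arithmetic--geometric mean inequality shows that
\begin{align*}
\Tr(Q^aGQ^{p-a}G)&=\sum\nolimits_{j,k}q_j^aq_k^{p-a}|G_{jk}|^2\\
&\le\sum\nolimits_{j,k}\Bigl(\frac apq_j^p+\frac{p-a}pq_k^p\Bigr)|G_{jk}|^2=\Tr(Q^pG^2).
\end{align*}
Therefore $f''(0)\le p(p+1)\Tr(Q^pG^2)$. The $p$th root is concave, so
$$
g'(0)=g(0)^{1-p}\Tr(Q^pG)
\qquad\text{and}\qquad
g''(0)\le(p+1)\,g(0)^{1-p}\Tr(Q^pG^2).
$$
These are the first and third assertions. The second follows from the Cauchy--Schwarz inequality $(\Tr Q^pG)^2\le\Tr(Q^p)\Tr(Q^pG^2)$ and the identity $\Tr Q^p=g(0)^p$. \qed

\section{Proof of Theorem \ref{thm:paving}}

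We color in two rounds. The first round leaves very few large eigenvalues, and the second removes them. The first round is governed by the following estimate, which we prove in Section \ref{sec:outlier}.

\begin{prop}[Outlier Estimate]\label{prop:outlier}
For $\gamma>0$ and $\eta,\xi\in(0,1)$, there is an integer $m_1$ with the following property. Let $A$ be Hermitian and satisfy the hypotheses of Theorem \ref{thm:paving}. A random coloring $\chi$ with $m_1$ colors satisfies
$$
\E\Tr(|A_\chi|-\eta I)_+\le\xi\,n\e^{-\ell}/\ell.
$$
\end{prop}

We also use the paving theorem \cite[Thm.~6.1]{MSS15}: for each $\eta>0$, there is an integer $m_0(\eta)$ such that every hollow Hermitian contraction has an $\eta$-paving with $m_0(\eta)$ colors.

Set $\eta=\eps/10$. It suffices to show that, for Hermitian $A$, a random coloring is a $5\eta$-paving with probability at least $\exp(-n\e^{-\ell}/2)$. Indeed, the two parts of the Cartesian decomposition of a general $A$ satisfy the same hypotheses. We color them independently and take the product coloring.

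Let $\chi_1$ and $\chi_2$ be independent random colorings with $m_1$ and $m_2$ colors, where these numbers will be chosen below. Condition on $\chi_1$, and put
$$
W=(|A_{\chi_1}|-\eta I)_+,\qquad\text{so that}\quad0\preceq W\preceq I.
$$
Fix a threshold $\delta>0$. Call a coordinate $i$ \emph{light} if $W_{ii}\le\delta$ and \emph{heavy} otherwise. There are at most $\Tr W/\delta$ heavy coordinates.

Let $v_i$ be the $i$th column of $W^{1/2}$. Apply Corollary \ref{cor:weaver} to the matrices $v_iv_i^*$ with $i$ light, taking $r=1$ and $\ell+2\le3\ell$ in place of $\ell$. With probability at least $\exp(-n\e^{-\ell-2})$, every set $J$ of light coordinates on which $\chi_2$ is constant satisfies
$$
\norm{W^{1/2}P_J}^2=\norm{\sum\nolimits_{i\in J}v_iv_i^*}\le\Cn_1\bigl(1/m_2+\delta\ell\bigr),
$$
where $\Cn_1$ is universal. Choose $\delta=\eta^2/(2\Cn_1\ell)$ and $m_2\ge\max\{2\Cn_1/\eta^2,m_0(\eta)\}$. The right-hand side is then at most $\eta^2$. Since $A_{\chi_1}$ is within $\eta$ of $\operatorname{sgn}(A_{\chi_1})W$ in norm, we conclude that
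\begin{equation}\label{eqn:lightcols}
\norm{A_{\chi_1}P_J}\le2\eta.
\end{equation}

On the heavy coordinates, at least one coloring with $m_2$ colors is an $\eta$-paving of the corresponding submatrix of $A$. The coloring $\chi_2$ agrees with it there with probability at least $m_2^{-\Tr W/\delta}$, independently of the light coordinates.

Suppose that both events occur. Consider a color class of the pair $(\chi_1,\chi_2)$, with light part $J$ and heavy part $J'$. On this class, $A$ and $A_{\chi_1}$ agree. By \eqref{eqn:lightcols},
$$
\norm{P_{J\cup J'}AP_{J\cup J'}}\le\norm{P_{J'}AP_{J'}}+2\norm{A_{\chi_1}P_J}\le5\eta.
$$
Average over $\chi_1$, using Jensen's inequality and Proposition \ref{prop:outlier}. The pair $(\chi_1,\chi_2)$ is a $5\eta$-paving with probability at least
$$
\exp\Bigl(-n\e^{-\ell-2}-\frac{\log m_2}{\delta}\,\E\Tr W\Bigr)
\ge\exp\Bigl(-n\e^{-\ell}\Bigl[\e^{-2}+\frac{2\Cn_1\xi\log m_2}{\eta^2}\Bigr]\Bigr).
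$$
Choose $\xi$, depending only on $\eta$, so that the bracket is at most $1/2$. This determines $m_1$, and the theorem holds with $m=(m_1m_2)^2$. \qed

\section{Proof of the Outlier Estimate}\label{sec:outlier}

This section adapts the argument of \cite{Tro08}, including the extrapolation method of \cite{BT91}. We work with normalized traces, which allows the order of the moment to be much smaller than $\log n$.

We need two published facts. The first is the matrix Rosenthal inequality \cite[Cor.~7.4]{MJCFT14}. For independent random positive semidefinite matrices $U_k$ and an integer $q\ge2$,
\begin{equation}\label{eqn:rosenthal}
\Bigl(\E\norm{\sum\nolimits_kU_k}_q^q\Bigr)^{1/2q}\le\norm{\sum\nolimits_k\E U_k}_q^{1/2}+\sqrt{2q}\,\Bigl(\sum\nolimits_k\E\norm{U_k}_q^q\Bigr)^{1/2q}.
\end{equation}
The second is V.~A.~Markov's inequality \cite[Sec.~2.9]{Tim63}: each coefficient of a polynomial of degree at most $D$ is bounded by $\e^D$ times its maximum modulus on $[-1,1]$.

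Put $\mu=\ell^{-1-\gamma}$ and $p=2\lceil\ell\rceil+2$, so that $2\ell\le p\le6\ell$ and $p\ge4$. Let $R_s$ be a diagonal projector that selects each coordinate independently with probability $s$. Define
$$
F(s)=\frac1n\E\Tr(R_sAR_s)^p.
$$
This is a polynomial of degree at most $p$ with $F(0)=0$. Compression does not increase a Schatten norm, so $F$ is nondecreasing on $[0,1]$, and $0\le F\le1$ there.

\subsection{A Small Sampling Rate}

Let $R$ and $R'$ be independent copies of $R_{\mu^2}$, and let $J$ be a uniformly random subset of $[n]$. Because $A$ is hollow, $RAR=4\E_J[P_JRARP_{J^c}]$. For fixed $J$, the selections on $J$ and $J^c$ are independent. Jensen's inequality therefore gives
$$
F(\mu^2)^{1/p}\le4\Bigl(\frac1n\E\norm{RAR'}_p^p\Bigr)^{1/p}.
$$
Let $y_k$ be the $k$th column of $RA$. Conditional on $R$, apply \eqref{eqn:rosenthal} with $q=p/2$ to $U_k=R'_{kk}y_ky_k^*$. The sum of their means has spectral norm at most $\mu^2$. After taking the $L_p$ norm with respect to $R$, we have
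$$
F(\mu^2)^{1/p}\le4\Bigl(\mu+\sqrt p\,\max\nolimits_k\bigl(\E\norm{y_k}_2^p\bigr)^{1/p}\Bigr).
$$
Next, apply the scalar case of \eqref{eqn:rosenthal} to $\norm{y_k}_2^2=\sum_jR_{jj}|a_{jk}|^2$. Since $\sum_j|a_{jk}|^2\le1$ and $\sum_j|a_{jk}|^p\le\mu^{p-2}$, we get $(\E\norm{y_k}_2^p)^{1/p}\le\mu+\sqrt p\,\mu$. Altogether,
\begin{equation}\label{eqn:small}
F(\mu^2)^{1/p}\le12p\mu.
\end{equation}

\subsection{Extrapolation}

Write $F(s)=\sum_{k=1}^pc_ks^k$. Markov's inequality, applied to $F(t^2)$ and to $F(\mu^2t^2)$, gives
$$
|c_k|\le\e^{2p}\qquad\text{and}\qquad|c_k|\le\e^{2p}\mu^{-2k}F(\mu^2).
$$
Let $\theta=\gamma/(4+4\gamma)$. Use the first bound for $k>\theta p$ and the second for $k\le\theta p$. By \eqref{eqn:small}, for $s\in[0,1]$,
$$
F(s)^{1/p}\le p^{1/p}\e^2\bigl(s^\theta+12p\mu^{1-2\theta}\bigr)\le\Cn_2\bigl(s^\theta+\ell^{-\gamma/2}\bigr),
$$
where $\Cn_2$ is universal.

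\subsection{The Number of Colors}

Choose an integer $m'$ with $\Cn_2(m')^{-\theta}\le\eta/(2\e)$. Then choose $\ell_0\ge1$ so that every $\ell\ge\ell_0$ satisfies
$$
\Cn_2\ell^{-\gamma/2}\le\eta/(2\e)\qquad\text{and}\qquad m'\e^{-\ell}\le\xi/\ell.
$$
Finally, let $m_1$ be a multiple of $m'$ with $m_1\ge\ell_0\e^{\ell_0}/(\xi\eta^2)$.

For $|x|\le1$ and every even $q\ge2$, we have $(|x|-\eta)_+\le(x/\eta)^q$. A random coloring with $m_1$ colors refines a random coloring with $m'$ colors, and refinement does not increase Schatten norms. Hence, for $\ell\ge\ell_0$,
$$
\E\Tr(|A_\chi|-\eta I)_+\le\eta^{-p}\,nm'F(1/m')\le nm'\e^{-2\ell}\le\xi n\e^{-\ell}/\ell.
$$
For $\ell<\ell_0$, we take $q=2$. Since $A$ is hollow, $\E\Tr A_\chi^2=\Tr A^2/m_1\le n/m_1$. The expectation is therefore at most $n/(m_1\eta^2)\le\xi n\e^{-\ell}/\ell$, which completes the proof of Proposition \ref{prop:outlier}. \qed

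\end{document}
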